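\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\D}{\,{\rm d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\vM}{{\bf M}}
\newcommand{\vv}{{\bf v}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
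\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title{\bf Global entropy solutions to the ultra--relativistic Euler system in several space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Euler system of a radiation fluid in Minkowski space of spatial dimension $d\ge2$. For arbitrary data of locally finite energy, we construct global solutions that satisfy the local conservation laws for energy and momentum and the local entropy inequality. The solutions carry no defect measure. They may contain null dust, the light speed limit of the fluid states. The proof rests on:
\begin{itemize}
\item A convex class of dissipative solutions, obtained by duality.
\item A restarting procedure that extracts the energy defect and sends it along light rays to any point of its chronological future.
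\item Regularization and convex integration, whose errors are paid for by this energy.
\end{itemize}
\end{abstract}

\section{Introduction}

A gas of massless particles in local equilibrium is described by its rest frame energy density $\varrho$, its pressure $p=\varrho/d$, and its unit timelike velocity $u$. Write $X=(t,x)\in R^{1+d}$ and $\G={\rm diag}(-1,1,\dots,1)$. The energy--momentum tensor and the entropy current are
\begin{equation}\label{i1}
T=(\varrho+p)\,u\otimes u+p\,\G,\qquad S=(\varrho+p)^{\frac d{d+1}}\,u .
\end{equation}
With $\Div$ the space--time divergence, the motion is governed by

\medskip\noindent{\bf the conservation of energy and momentum}
\begin{equation}\label{i2}
\Div T=0;
\end{equation}
{\bf the entropy inequality}
\begin{equation}\label{i3}
\Div S\ge0;
\end{equation}
{\bf the initial conditions}
\begin{equation}\label{i4}
(T^{00},\dots,T^{d0})(0,\cdot)=U_0=(E_0,\vM_0),\qquad S^0(0,\cdot)=s_0 .
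\end{equation}

In the variables $U=(E,\vM)=(T^{00},\dots,T^{d0})$, this is a hyperbolic system of conservation laws with the convex entropy $-S^0$. The physical states fill the cone $|\vM|<E$. The flux is positively one--homogeneous in $U$ and extends continuously to the closed cone, where it takes the form of \emph{null dust}, $T=\ell\otimes\ell$ with $\ell$ lightlike. It is therefore defined even when $U$ is a measure, cf. Goffman and Serrin \cite{GS}. The energy estimate controls $U$ precisely as a measure.

The following is known about the Cauchy problem.
\begin{itemize}
\item Smooth solutions exist for a short time (Makino and Ukai \cite{MU}), and they may form shocks (Christodoulou \cite{Ch}).
\item For $d=1$, Smoller and Temple \cite{ST} obtained global entropy solutions for large $BV$ data. The compensated compactness theory for relativistic fluids, see \cite{HLM} and the recent work \cite{LL}, also relies on a reduction to one space variable.
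\item For non--relativistic compressible fluids, the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS1,DS2} gives global entropy solutions for a dense set of data, see Boutros and Markfelder \cite{BM}.
\item Very recently, Demmel and Wiedemann \cite{DW} constructed weak solutions of the incompressible Euler system on the torus for all $L^2$ data. Their solutions satisfy the inequality for the \emph{total} energy. The local inequality is left open there.
\end{itemize}
To our knowledge, global existence for \eqref{i1}--\eqref{i4} with general data has been open in every dimension $d\ge2$.

We prove it for all data of locally finite energy, with no assumption of smallness, symmetry, regularity or decay. In fact, every dissipative solution is a weak limit of entropy solutions with \emph{the same} data. There is one qualification: our entropy solutions are allowed to contain null dust. This is unavoidable for measure data. For integrable data, we do not decide whether dust can be forced to form. We show that concentration is the only possible obstruction to a solution in $L^1_{\rm loc}$, and that the dust can be avoided at the price of an arbitrarily small loss of entropy at $t=0$.

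The starting point is an idea used by Feireisl \cite{F} for the Euler system of gas dynamics, see also \cite{FJL}. Dissipative solutions form a convex set, and a solution with a positive energy defect can be restarted so that the defect is put to use. In \cite{F} the defect is turned into entropy. We turn it into light. The strategy of mixing a solution with a small multiple of a restarted one, mollifying, and then adding oscillations appears in \cite{DW}, which is the closest earlier work. There the energy gained is a single number that can be spent anywhere. Here all constraints are local, and three new problems arise:
\begin{itemize}
\item The energy must be carried to the place where it is needed without exceeding the speed of light.
\item Thin beams of radiation must be smoothed out while $T$ remains positive and trace free.
\item The oscillations must reproduce the entropy current together with $T$.
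\end{itemize}

Section \ref{d} introduces dissipative solutions and proves their existence. Section \ref{e} shows how the energy defect absorbs small errors. The main result is stated in Section \ref{m} and proved in Section \ref{p}. Section \ref{c} collects some final comments.

\section{Dissipative solutions}\label{d}

Throughout, $d\ge2$, $n=d+1$, $k=1/d$ and $q=1+k$. The dot denotes the Euclidean product, $e_0=(1,0,\dots,0)$, and $\|\cdot\|$ is the total variation of a measure. Weak convergence of measures is tested on $C_c(R^n)$. Let
\[
\cV=\{a\in R^n\ |\ a^0\ge|{\bf a}|\},\qquad [a]=\sqrt{(a^0)^2-|{\bf a}|^2}.
\]
Then $a\cdot b\ge[a][b]$ on $\cV$. Vectors in $\partial\cV$ are called null, and those in $\inte\cV$ timelike.

\subsection{The relaxed state space}

Let $\cZ$ be the space of pairs $z=(T,S)$ with $T$ symmetric, $\G:T=0$, and $S\in R^n$. We write $Te_0=(E,\vM)$ and $s=S^0$. The set $\cF\subset\cZ$ of \emph{fluid states} \eqref{i1} is given by
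\begin{equation}\label{d1}
T=V\otimes V+\frac{m^q}n\G,\quad S=m^{\frac{1-k}2}V,\qquad V=m^{q/2}u,\quad m>0,\quad u\in\cV,\ [u]=1 .
\end{equation}
Thus $S=mu$. The closure $\overline\cF$ consists of $\cF$ and the dust states $(\ell\otimes\ell,0)$, $\ell\in\partial\cV$, which include the vacuum. We set
\[
\cC=\overline{\rm conv}\,\cF,\qquad \cC_0=\{T\ge0\ |\ \G:T=0\}.
\]

Any symmetric matrix $\Sigma\ge0$ can be written as
\begin{equation}\label{d2}
\Sigma=\sum_{i=1}^na_i\otimes a_i,\qquad a_i\in{\rm range}\,\Sigma,\qquad a_i\cdot\G a_i=\frac1n\,\G:\Sigma ,
\end{equation}
cf. Sturm and Zhang \cite{SZ}. Indeed, take $a_i=\Sigma^{1/2}f_i$, where $(f_i)$ is an orthonormal basis in which $\Sigma^{1/2}\G\Sigma^{1/2}$ has a constant diagonal. In particular, the cone $\cC_0$ is generated by dust. It follows that $\cC_0\times\{0\}\subset\cC$, that $\cC+(\cC_0\times\{0\})=\cC$, and that $\cC$ has interior points in $\cZ$. The convex conditions
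\begin{equation}\label{d3}
T\in\cC_0,\qquad S\in\cV,\qquad |\vM|\le E,\qquad |T|+|S|^q\le cE
\end{equation}
hold on $\cF$, hence on $\cC$.

For a timelike $\beta$, let $z_\beta=(T_\beta,S_\beta)$ be the fluid state with $m=[\beta]^{-d}$ and $u=-\G\beta/[\beta]$. Set
\[
\Psi(\beta)=\frac1nS_\beta=-\frac1n[\beta]^{-n}\G\beta,\qquad I_\beta(z)=T\beta+\Psi(\beta)-S .
\]
The vector $I_\beta(z)$ is the covariant form of the Bregman divergence of $z$ from $z_\beta$.

\begin{Lemma}\label{L1}
If $z\in\cC$, then $I_\beta(z)\in\cV$. Moreover, $I^0_\beta(z)=0$ if and only if $z=z_\beta$.
\end{Lemma}

\begin{proof}
Let first $z\in\cF$. By Lorentz covariance and scaling, we may take $\beta=e_0$. Write $u=(\cosh y,{\bf e}\sinh y)$ with $|{\bf e}|=1$. The spatial part of $I_\beta(z)$ is parallel to ${\bf e}$, and
\[
2\,I_\beta(z)\cdot(1,\pm{\bf e})=m^q\big(e^{\pm y}-m^{-k}\big)^2+\Big[\Big(1-\frac2n\Big)m^q+\frac2n-m^{1-k}\Big].
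\]
As $q(1-2/n)=1-k$, Young's inequality shows that the last bracket is positive unless $m=1$. Hence $I_\beta(z)$ is timelike for $z\in\cF\setminus\{z_\beta\}$, and $I_\beta(z_\beta)=0$. This proves the first claim.

For any $\beta$, the function $I^0_\beta$ is also positive on dust. By \eqref{d3}, it grows at least linearly on $\cC$. So for each $\ep>0$ we have $|z-z_\beta|\le\ep+c_\ep I_\beta^0(z)$ on $\overline\cF$. This convex inequality extends to $\cC$, which gives the second claim.
\end{proof}

For $\beta=(1,-\vv)/\vt$, the quotient $I^0_\beta/\beta^0$ equals
\[
L_{\vv,\vt}(z)=E-\vv\cdot\vM-\vt s+\frac1n\vt^n(1-|\vv|^2)^{-n/2}.
\]
We use this formula for $|\vv|<1$ and $\vt\ge0$. Define the convex function $\cE$ by
\[
E-\cE(\vM,s)=\inf_{\vv,\vt}L_{\vv,\vt}(z).
\]
It is non--decreasing in $s$, and $|\vM|\le\cE(\vM,s)\le|\vM|+c|s|^q$.

\begin{Lemma}\label{L2}
On $\cC$ we have $E\ge\cE(\vM,s)$, with equality exactly on $\overline\cF$. The function $\cE$ is strictly increasing in $s\ge0$.
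\end{Lemma}

\begin{proof}
The inequality follows from Lemma \ref{L1}. If $s=0$, then $S=0$, and equality means $E=|\vM|$. This holds exactly when all the null vectors in the decomposition \eqref{d2} of $T$ are parallel.

Let $s>0$. Fluid states satisfy $\vM=s^q(u^0)^{-k}{\bf u}$. Since $k<1$, there is a fluid state $z_\beta$ with the given $(\vM,s)$. The infimum defining $\cE(\vM,s)$ is attained at this $\beta$, for which $\vt>0$. This gives the strict monotonicity, as well as $E-\cE(\vM,s)=I^0_\beta(z)/\beta^0$. Lemma \ref{L1} completes the proof.
\end{proof}

\subsection{Definition of solutions}

We consider $\cZ$--valued Radon measures $J=(T,S)$ on $R^n$ that vanish for $t<0$. Let $\chi:R^n\to[0,1]$ be measurable. We say that $J$ \emph{takes values in} $\chi\cC$ if
\[
\int\phi\D J\in\Big(\int\phi\chi\D X\Big)\,\cC\quad\mbox{for all}\ 0\le\phi\in C_c(R^n),
\]
with the convention $0\cdot\cC=\cC_0\times\{0\}$. This condition is convex and weakly closed. Equivalently, $S$ is a function in $L^q_{\rm loc}$, the absolutely continuous part $J^a$ belongs to $\chi\cC$ a.e., and the singular part $T^s$ is $\cC_0$--valued. When measures are added, their weights $\chi$ add up.

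For such $J$ and any $\phi\in C_c^\infty(R^n)$,
\[
\int\big(-\partial_t\phi-|\nabla_x\phi|\big)\D E\le\big\langle(\Div T)^0,\phi\big\rangle .
\]
Take for $\phi$, on $\{t\ge0\}$, a product of non--increasing functions of $t$ and of (a smoothing of) $t+|x-x_0|$. This yields three facts.
\begin{itemize}
\item[(E1)] The mass of $J$ on a compact set is bounded in terms of the value of $\Div T$ on one test function.
\item[(E2)] $J$ vanishes outside $\supp(\Div T)+\cV$.
\item[(E3)] If $\Div T$ is a measure, then $J$ does not charge $N\times R^d$ for any Lebesgue null set $N\subset R$.
\end{itemize}

The \emph{initial data} consist of a $\cV$--valued Radon measure $U_0=(E_0,\vM_0)$ on $R^d$ and a function $s_0\ge0$ such that
\begin{equation}\label{d4}
\cE(\vM_0^a,s_0)\le E_0^a\quad\mbox{a.e.}
\end{equation}
The natural choice of $s_0$ is the entropy density of the state determined by $U_0^a$. It gives equality in \eqref{d4}. The weak form of \eqref{i2}--\eqref{i4} reads
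\begin{equation}\label{d5}
\Div T=U_0\,\delta_{t=0},\qquad \Div S\ge s_0\,\delta_{t=0}\qquad\mbox{in}\ \mathcal D'(R^n).
\end{equation}

\begin{Definition}[\bf Entropy solution]
A measure $J=(T,S)$ vanishing for $t<0$ is an \emph{entropy solution} if \eqref{d5} holds and
\[
J=z\D X+(\ell\otimes\ell,0)\,\mathfrak n .
\]
Here $z\in L^1_{\rm loc}$ takes values in $\cF\cup\{0\}$, $\ell$ is a Borel field of null vectors with $\ell^0=1$, and $\mathfrak n\ge0$ is a measure singular with respect to $|z|\D X$. We call $\mathfrak n$ the \emph{dust}. If $\mathfrak n=0$, then $J$ is a weak entropy solution of \eqref{i1}--\eqref{i4} in the usual sense.
\end{Definition}

Dust and fluid never occupy the same place. Thus $T$ is the exact flux of the measure $U=Te_0$.

\begin{Definition}[\bf Dissipative solution]
A measure $J$ vanishing for $t<0$ is a \emph{dissipative solution} if \eqref{d5} holds and $J$ takes values in $1_{t>0}\,\cC$. Its \emph{energy defect} is the non--negative measure
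\[
\cD[J]=\big(E^a-\cE(\vM^a,s)\big)\D X+\big(E^s-|\vM^s|\big).
\]
Its \emph{turbulent region} is the open set $\supp\cD[J]+\inte\cV$.
\end{Definition}

By Lemma \ref{L2}, the entropy solutions are exactly the dissipative solutions with $\cD[J]=0$. By (E1), the dissipative solutions with given data form a convex set that is compact and metrizable in the weak topology.

\subsection{Existence and restarting}

The next result gives both the existence of dissipative solutions and a way of restarting them locally. Its proof is a duality argument in the spirit of Brenier \cite{B} and of Eiter and Lasarzik \cite{EL}.

\begin{Proposition}\label{P1}
Let $\chi\in BV_{\rm loc}(R^n;[0,1])$. Let $g$ be a vector measure and $\sigma$ a scalar measure. Suppose that all three vanish for $t<0$, and that
\begin{equation}\label{d6}
\beta\cdot g+\Psi(\beta)\cdot\nabla\chi\ge\sigma\quad\mbox{as measures, for every timelike}\ \beta .
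\end{equation}
Then there is $J$ with values in $\chi\cC$, vanishing for $t<0$, such that $\Div T=g$ and $\Div S\ge\sigma$.
\end{Proposition}

\begin{proof}
Consider all pairs $(\Div T,\Div S-\mu)$, where $J$ takes values in $\chi\cC$ and vanishes for $t<0$, and $\mu\ge0$. They form a convex set. It is weakly closed in $\mathcal D'$, since by (E1) the measures $J$ behind a convergent net have a convergent subnet.

Suppose that $(g,\sigma)$ is not in this set. By the Hahn--Banach theorem, there are test functions $\varphi$, $\psi$ such that
\begin{equation}\label{d7}
\int\big(S\cdot\nabla\psi-T:\nabla\varphi\big)+\int\psi\D\mu\ge1+\int\varphi\cdot{\rm d}g-\int\psi\D\sigma
\end{equation}
for all such $J$ and $\mu$. Varying $\mu$, we get $\psi\ge0$. Taking for $J$ arbitrary dust, we see that $\varphi\cdot\ell$ is non--increasing along every ray in $\{t\ge0\}$ with null direction $\ell$. As $\varphi$ has compact support, $\varphi\in\cV$ for $t\ge0$.

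For $\ep>0$, put $\varphi_\ep=\varphi+\ep e_0$. On $\{t\ge0\}$, let $z=(T,S)$ equal $z_{\varphi_\ep/\psi}$ where $\psi>0$, and $0$ elsewhere. Let
\[
\Pi=\psi\,\Psi(\varphi_\ep/\psi)=-\frac1n\psi^n[\varphi_\ep]^{-n}\G\varphi_\ep .
\]
Both fields are smooth and compactly supported. Direct differentiation gives $\partial_\psi\Pi=S$ and $\partial_\varphi\Pi=-T$. Hence $\Div\Pi=S\cdot\nabla\psi-T:\nabla\varphi$.

Insert $J=\chi z$ and $\mu=0$ in \eqref{d7}. Condition \eqref{d6} holds also for variable $\beta$, so the left--hand side becomes
\[
-\int\Pi\cdot{\rm d}\nabla\chi\le\int_{\{\psi>0\}}\varphi_\ep\cdot{\rm d}g-\int\psi\D\sigma .
\]
Letting $\beta\to\infty$ along rays in \eqref{d6} shows that $g$ is $\cV$--valued, so $\varphi\cdot g\ge0$. For small $\ep$, this contradicts \eqref{d7}.
\end{proof}

For $\chi=1_{t>0}$, $g=U_0\delta_{t=0}$ and $\sigma=s_0\delta_{t=0}$, condition \eqref{d6} follows from \eqref{d4}. Thus \emph{dissipative solutions exist for all initial data}.

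\section{The energy defect as a source of energy}\label{e}

Fix a dissipative solution $\bar J=(\bar T,\bar S)$. Let $\cD$ be its energy defect, $\Delta=\supp\cD$, and $\cO=\Delta+\inte\cV$ its turbulent region. The aim of this section is the following result.

\begin{Proposition}[\bf Absorption of small errors]\label{P2}
For every compact $K\subset\cO$ there is $\delta\in(0,1]$ with the following property. Let a vector measure $g$ and a function $\sigma$ be supported in $K$, with $\|g\|+\|\sigma\|_{L^q}\le\delta$. Then there is a measure $J$ with values in $1_{t>0}\,\cC$, equal to $\bar J$ outside $\cO$, such that
\[
\Div T=U_0\,\delta_{t=0}+g,\qquad\Div S\ge s_0\,\delta_{t=0}+\sigma .
\]
\end{Proposition}

\subsection{The support of the defect}

\begin{Lemma}\label{L3}
The measure $\cD$ is concentrated on $\cO$. Every open set that meets $\Delta$ contains two spacelike separated points of $\Delta\cap\cO$.
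\end{Lemma}

\begin{proof}
Assume $\Delta\ne\emptyset$. Then $\cO=\{t>f(x)\}$ for a $1$--Lipschitz function $f$, and $\Delta\subset\overline\cO$. Let $f_\ep$ be a mollification of $f$ with $|f_\ep-f|\le\ep$. Let $\zeta$ be smooth, bounded and non--decreasing, with $\zeta'=1$ on $[-1,1]$. We test the energy equation by $\ep\phi\,\zeta((t-f_\ep)/\ep)$, where $0\le\phi\in C_c^\infty$, and find
\[
\int\phi\,\zeta'\,\big({\rm d}\bar E-\nabla f_\ep\cdot{\rm d}\bar\vM\big)=O(\ep).
\]
As $|\nabla f_\ep|\le1$, the measure $\bar E-|\bar\vM|$ does not charge the graph of $f$. Since $\cD\le\bar E-|\bar\vM|$, the first claim follows.

Next we show that $\cD$ does not charge any Lipschitz curve $x=\gamma(t)$. Take mollifications $\gamma_\ep$ with $|\gamma_\ep-\gamma|\le\ep/2$ and $\gamma_\ep'\to\gamma'$ a.e. Take $\eta\in C_c^\infty(R^d;R^d)$ with $\eta(y)=y$ for $|y|\le1$. We test the equations for $\bar T$ by
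\[
\ep\,\phi\,\eta^i\big((x-\gamma_\ep(t))/\ep\big),\qquad i=1,\dots,d .
\]
The gradients of these functions are bounded and tend to zero off the curve. By (E3), they tend to $\phi\,(-\gamma_i',{\bf e}_i)$ at $\bar E$--a.e. point of the curve. Hence, on the curve, the density ${\rm d}\bar T/{\rm d}\bar E$ annihilates $d$ independent vectors. It has rank one, so it is dust, and $\cD$ vanishes there.

Now suppose that an open set contains no spacelike separated pair of points of $\Delta$. Then its intersection with $\Delta$ lies on a Lipschitz curve. So the open set has $\cD$--measure zero and does not meet $\Delta$. Finally, spacelike separation is an open condition, and $\Delta\cap\cO$ is dense in $\Delta$ by the first claim.
\end{proof}

\subsection{Transport along light rays}

Let $\cB$ be the set of vector measures with compact support in $\{t>0\}$ that have the form $\Div B$, where $B$ is $\cC_0$--valued and vanishes for $t<0$. This is a convex cone. By (E1), it is closed under weak limits with supports in a fixed compact subset of $\{t>0\}$. In particular, we may average its elements.

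For a null vector $\ell$, the light segment
\begin{equation}\label{e1}
b(X,\ell)=\ell\otimes\ell\int_0^1\delta_{X+r\ell}\D r\qquad\mbox{satisfies}\qquad\Div b(X,\ell)=\ell\,(\delta_X-\delta_{X+\ell}).
\end{equation}
The corresponding infinite ray has divergence $\ell\,\delta_X$. Every vector in $\cV$ is a sum of two null vectors. Hence $\cB$ contains all $\cV$--valued measures with compact support in $\{t>0\}$.

\begin{Lemma}\label{L4}
For every compact $K\subset\cO$ there are a compact set $K'$, $K\subset K'\subset\cO$, and $\delta'>0$ such that
\[
e_0\,1_{K'}\cD+g\in\cB\quad\mbox{whenever}\ \supp g\subset K,\ \|g\|\le\delta' .
\]
\end{Lemma}

\begin{proof}
{\bf Step 1.} Suppose that $\ell_i=Y-Y_i$, $i=1,2$, are linearly independent null vectors. Then $\ell_1+\ell_2-ce_0\in\cV$ for some $c>0$. The measures
\[
\ell_i(\delta_{Y_i}-\delta_Y),\qquad(2\ell_i^0e_0-\ell_i)\delta_{Y_i},\qquad(\ell_1+\ell_2-ce_0)\delta_Y
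\]
all belong to $\cB$. Adding them, we obtain
\begin{equation}\label{e2}
e_0\big(2\ell_1^0\delta_{Y_1}+2\ell_2^0\delta_{Y_2}-c\,\delta_Y\big)\in\cB .
\end{equation}

{\bf Step 2.} Let $Y\in\cO$. By Lemma \ref{L3}, there are spacelike separated points $X_1,X_2\in\Delta\cap\cO$ such that both vectors $Y-X_i$ are timelike. In a suitable inertial frame,
\[
X_{1,2}=(0,\pm a,0,\dots,0),\qquad Y=(\tau,b,0,\dots,0),\qquad a>0,\quad\tau>a+|b| .
\]
Choose $r>0$ with $\sqrt{a^2+r^2}+\sqrt{b^2+r^2}=\tau$. As $d\ge2$, we may set
\[
Y_\pm=\big(\sqrt{a^2+r^2},0,\pm r,0,\dots,0\big).
\]
Each of the points $Y_\pm$ is reached from $X_1$ and $X_2$ by two independent null vectors. The point $Y$ is reached in the same way from $Y_+$ and $Y_-$. Three applications of \eqref{e2} in the original frame give
\begin{equation}\label{e3}
e_0\big(\Lambda\delta_{X_1}+\Lambda\delta_{X_2}-\delta_Y\big)\in\cB
\end{equation}
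for some $\Lambda<\infty$. The construction can be made locally continuous in $(X_1,X_2,Y)$. So \eqref{e3} holds with a single $\Lambda$ on a product $N_1\times N_2\times N$ of compact neighbourhoods in $\cO$.

{\bf Step 3.} Cover $K$ by finitely many such sets $N$. Let $K'$ be the union of $K$ and the corresponding sets $N_1$, $N_2$. Each $N_i$ has positive $\cD$--measure. We average \eqref{e3} in $X_i$ with respect to the normalized restriction of $\cD$ to $N_i$, and integrate in $Y$. This shows that $e_0(1_{K'}\cD-\mu)\in\cB$ for every $\mu\ge0$ of sufficiently small mass supported in $K$.

Take $\mu=\sqrt2\,|g|$. Then $g+e_0\mu$ is $\cV$--valued, so it belongs to $\cB$. Adding the two elements proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{P2}}

Call a smooth function $\chi:R^n\to[0,1]$ a \emph{causal cut--off} if $\nabla\chi\in\cV$ and $\supp\chi\subset K''+\cV$ for some compact $K''\subset\cO$. Mollifying the indicator function of a set of the form $K''+\cV$ gives a causal cut--off equal to $1$ near any prescribed compact subset of $\cO$.

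Let $K'$ be as in Lemma \ref{L4}. Take a causal cut--off equal to $1$ near $K'$ and multiply it by $1-e^{-t}$. The result is a causal cut--off $\chi$ with
\[
\alpha:=\partial_t\chi-|\nabla_x\chi|\ge\alpha_0>0\quad\mbox{on}\ K' .
\]
Put
\[
\nu=\alpha_01_{K'}\cD,\qquad\lambda=1_K\,\alpha\,\big|\cE(\bar\vM^a,\bar s+\sigma/\alpha)-\cE(\bar\vM^a,\bar s)\big| .
\]
The function $\cE$ is continuous and bounded by $|\vM|+c|s|^q$. Therefore $\|\lambda\|_{L^1}\to0$ as $\|\sigma\|_{L^q}\to0$.

We restart the part $\chi\bar J$ of the solution, withholding the energy $\nu$ and adding the entropy $\sigma$. To this end, consider the sources
\[
g'=\bar T\nabla\chi+e_0(\lambda-\nu),\qquad\sigma'=\bar S\cdot\nabla\chi+\sigma .
\]
For $\beta=(1,-\vv)/\vt$, Lemma \ref{L1} gives
\begin{align*}
\beta\cdot g'+\Psi(\beta)\cdot\nabla\chi-\sigma'&=I_\beta(\bar J)\cdot\nabla\chi+\beta^0(\lambda-\nu)-\sigma\\
&\ge\beta^0\big(\alpha L_{\vv,\vt}(\bar J)-\vt\sigma+\lambda-\nu\big)\ge\beta^0(\alpha\cD-\nu)\ge0 .
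\end{align*}
Here the constant terms of $I_\beta$ and $L_{\vv,\vt}$ are multiplied by the Lebesgue measure. In the second inequality, we used the definition of $\cE$ at the point $(\bar\vM^a,\bar s+\sigma/\alpha)$.

Proposition \ref{P1} now provides $J'$ with values in $\chi\cC$, $\Div T'=g'$ and $\Div S'\ge\sigma'$. If $\delta$ is small, Lemma \ref{L4} provides a $\cC_0$--valued $B$ with $\Div B=e_0\nu+g-e_0\lambda$. By (E2), both $J'$ and $B$ are supported in $\cO$. The measure
\[
J=(1-\chi)\bar J+J'+(B,0)
\]
has all the required properties. \qed

\section{Entropy solutions -- the main result}\label{m}

\begin{Theorem}[\bf Global existence]\label{T1}
Let $d\ge2$. For any initial data $(U_0,s_0)$, the ultra--relativistic Euler system admits an entropy solution in $[0,\infty)\times R^d$.

More precisely, let $\bar J$ be any dissipative solution with these data, and let $\cO$ be its turbulent region. Then $\bar J$ is the weak limit of a sequence of entropy solutions with the same data that coincide with $\bar J$ outside $\cO$ and contain no dust in $\cO$.
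\end{Theorem}

\begin{Corollary}\label{C1}
Let the data $(U_0,s_0)$ be given.
\begin{enumerate}
\item {\bf Integrable solutions.} There is an entropy solution in $L^1_{\rm loc}$ if and only if there is a dissipative solution in $L^1_{\rm loc}$.
\item {\bf Solutions without dust.} If $s_0>0$ a.e. and $0<\lambda<1$, then the data $(U_0,\lambda s_0)$ admit an entropy solution with $\mathfrak n=0$.
\item {\bf Non--uniqueness.} Suppose that some dissipative solution has a non--zero energy defect, or a non--zero entropy production $\Div S-s_0\delta_{t=0}$. Then there are infinitely many entropy solutions.
\end{enumerate}
\end{Corollary}

By the first item, oscillations of approximate solutions never obstruct the existence of integrable entropy solutions. By the third, no entropy solution containing an entropy producing shock is unique.

\begin{Remark}
Dust cannot be omitted from Theorem \ref{T1}. Take $U_0=(1,{\bf e})\delta_0$ with $|{\bf e}|=1$, and $s_0=0$. The current $T(1,-{\bf e})$ is $\cV$--valued and divergence free, and it vanishes for $t<0$. Hence it is zero, and every solution is pure dust.
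\end{Remark}

\section{Proof of the main result}\label{p}

We keep the notation of Section \ref{e} and assume $\cO\ne\emptyset$, since otherwise $\bar J$ is already an entropy solution. Let $\cU$ be the set of dissipative solutions with the given data that coincide with $\bar J$ outside $\cO$.

\subsection{Regularization}

Fix a smooth probability density $\omega$ with compact support in $\inte\cV$, and put $\omega_h=h^{-n}\omega(\cdot/h)$. If $T$ has a singular part, then $T*\omega_h-T$ is not small in total variation. The next lemma corrects this by means of slightly bent light rays.

\begin{Lemma}\label{L5}
Let $J$ be a dissipative solution and let $\xi\in C_c^\infty(\{t>0\};\cV)$. Then there are $\cC_0$--valued measures $B_h$, supported at distance $o(1)$ from $\supp\xi$, such that
\[
\|B_h\|\to0,\qquad\big\|(T*\omega_h-T)\xi+\Div B_h\big\|\to0\qquad\mbox{as}\ h\to0 .
\]
\end{Lemma}

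\begin{proof}
Write $T=\Theta E$, where $\Theta$ is a bounded Borel field with values in $\cC_0$. By \eqref{d2} and a measurable selection, $T\xi$ is a sum of $n$ measures of the form $\ell\mu$. Here $\ell(X)\in{\rm range}\,\Theta(X)$ is null with $\ell^0=1$, and $\mu=aE$, where $a\ge0$ is bounded and vanishes outside $\supp\xi$. Also,
\[
\|(T*\omega_h)\xi-(T\xi)*\omega_h\|=O(h).
\]
It therefore suffices to treat $(\ell\mu)*\omega_h-\ell\mu$. Fix $L\ge1$. Let $(\ell\mu)^\sharp$ be the push forward of $\ell\mu$ under $X\mapsto X+hL\,\ell(X)$.

{\bf Step 1.} We claim that
\begin{equation}\label{p1}
\big\|(\ell\mu)^\sharp*\omega_h-(\ell\mu)*\omega_h\big\|\to0\quad\mbox{as}\ h\to0 .
\end{equation}
For vector fields $w\in L^1(E)$ with compact support in $\{t>0\}$, consider the seminorm
\[
N(w)=\limsup_{h\to0}\,h\,\big\|\Div\big((wE)*\omega_h\big)\big\|\le c\,\|w\|_{L^1(E)} .
\]
If $w=\Theta b$ with $b\in C_c^\infty(\{t>0\};R^n)$, then $\Div(wE)=T:\nabla b$ is a finite measure, so $N(w)=0$. By density, $N(w)=0$ whenever $w\in{\rm range}\,\Theta$ a.e. (Such an invariance of a divergence free measure along its own range is familiar from \cite{DR}.)

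Split $\supp\xi$ into finitely many Borel sets $A$ on which $|\ell-\ell_A|\le\ep$, with $\ell_A$ constant. Replacing $\ell$ by $\ell_A$, both in the amplitude and in the shift, changes the norm in \eqref{p1} by at most $cL\ep\|\mu\|$. After this replacement, the contribution of $A$ is at most
\[
c\,hL\,\big\|\ell_A\cdot\nabla\big((1_A\mu)*\omega_h\big)\big\| .
\]
Its upper limit is
\[
cL\,N(a1_A\ell_A)=cL\,N\big(a1_A(\ell_A-\ell)\big)\le cL\ep\,\mu(A).
\]
As $\ep$ is arbitrary, \eqref{p1} follows.

{\bf Step 2.} For $Y\in\supp\omega$, the vector $W=L\ell+Y$ is timelike and $[W]\le c\sqrt L$. Choose measurably a unit vector $f=(0,{\bf f})$ orthogonal to $W$, and put
\[
\ell_\pm=\tfrac12\big(W\pm[W]f\big).
\]
These vectors are null, their sum is $W$, and $|\frac2L\ell_\pm-\ell|\le cL^{-1/2}$. By \eqref{e1}, the broken segment
\[
\frac2{Lh}\Big(b(X,h\ell_+)+b(X+h\ell_+,h\ell_-)\Big)
\]
has mass $O(Lh)$. Its divergence equals $\ell\,(\delta_X-\delta_{X+hW})$, up to a measure of mass $O(L^{-1/2})$.

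Integrating with respect to $\omega(Y)\D Y\D\mu(X)$, we obtain a $\cC_0$--valued measure $B$ with
\[
\|B\|\le cLh,\qquad\big\|\Div B-\ell\mu+(\ell\mu)^\sharp*\omega_h\big\|\le cL^{-1/2} .
\]
Combine this with \eqref{p1}, and let $L=L(h)\to\infty$ sufficiently slowly.
\end{proof}

Fix $z_*\in\inte\cC$. For $J\in\cU$, write
\[
Z_h=(T_h,S_h)=(1-h)\,J*\omega_h+hz_* .
\]
On $\{t>ch\}$, this field is smooth, takes values in $\inte\cC$, and satisfies $\Div T_h=0$ and $\Div S_h\ge0$.

\begin{Lemma}\label{L6}
Let $J\in\cU$, let $\mathcal N$ be a weak neighbourhood of $J$, and let $K\subset\cO$ be compact. For every small $\theta>0$ and all $h<h(\theta)$, there is $J^{\theta,h}\in\cU\cap\mathcal N$ such that
\[
J^{\theta,h}=(1-\theta)Z_h+\theta R\quad\mbox{on}\ K .
\]
Here $R$ takes values in $1_{t>0}\,\cC$, and its mass on compact sets is bounded independently of $\theta$ and $h$.
\end{Lemma}

\begin{proof}
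Choose $\tau$ so large that $K$, and the supports of the test functions defining $\mathcal N$, lie in $\{t<\tau\}$. Let $\chi$ be a causal cut--off equal to $1$ near $K$. Let $\zeta(t)$ be smooth and non--decreasing, equal to $0$ for $t\le\tau$ and to $1$ for $t\ge\tau+1$.

We have $\nabla(\chi\zeta)=\zeta\nabla\chi+\chi\zeta'e_0$, and both terms are $\cV$--valued. By Lemma \ref{L1} and Proposition \ref{P1}, there is $J'$ with values in $\chi\zeta\,\cC$ such that
\[
\Div T'=\zeta\,T\nabla\chi+\chi\zeta'\,T_he_0,\qquad\Div S'\ge\zeta\,S\cdot\nabla\chi+\chi\zeta'S_h^0 .
\]
By (E2), $J'$ is supported in $\cO\cap\{t\ge\tau\}$. The field $\xi=(1-\zeta)\nabla\chi$ has compact support in $\cO\setminus K$. With $B_h$ from Lemma \ref{L5}, set
\[
\hat J=(1-\chi)J+\chi(1-\zeta)Z_h+J'+(B_h,0).
\]

For small $h$, this measure takes values in $1_{t>0}\,\cC$. It equals $\bar J$ outside $\cO$ and $Z_h$ on $K$. It converges weakly to $J$ on $\{t<\tau\}$ as $h\to0$. Moreover,
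\[
\Div\hat T=U_0\delta_{t=0}+g_h,\qquad\Div\hat S\ge s_0\delta_{t=0}+\sigma_h,
\]
where
\[
g_h=(T_h-T)\xi+\Div B_h,\qquad\sigma_h=(S_h-S)\cdot\xi .
\]
These errors are supported in a fixed compact subset of $\cO$. We have $\|g_h\|\to0$ by Lemma \ref{L5}, and $\|\sigma_h\|_{L^q}\to0$ because $S\in L^q_{\rm loc}$.

For $h<h(\theta)$, Proposition \ref{P2} thus applies to the sources $-\frac{1-\theta}\theta(g_h,\sigma_h)$. Call the resulting measure $R$. It is locally bounded by (E1), uniformly in $\theta$ and $h$. Then $J^{\theta,h}=(1-\theta)\hat J+\theta R$ has the required properties.
\end{proof}

\subsection{Oscillations at constant pressure}

The next lemma is the only place where we need more about $\cC$ than the results of Section \ref{d}.

\begin{Lemma}\label{L7}
Let $\cW\subset\inte\cC$ be compact. There is a compact set $\cF_\cW\subset\cF$ such that every $z\in\cW$ is a finite convex combination of states in $\cF_\cW$ with a common value of $m$.
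\end{Lemma}

\begin{proof}
{\bf Step 1.} On the convex set $\{(m,S)\ |\ S\in\cV,\ 0<m\le[S]\}$, define
\[
\Phi(m,S)=m^{k-1}S\otimes S+\frac1nm^{1+k}\G .
\]
The fluid states are those with $T=\Phi([S],S)$. We claim that $\xi\cdot\Phi\xi$ is convex for every $\xi\in R^n$.

The function $m^{k-1}y^2$ is convex in $(m,y)$. This settles the case $\xi\cdot\G\xi\ge0$. Otherwise, we may assume $\xi\in\cV$ and $[\xi]=1$, so that $y=S\cdot\xi\ge m$. The function $m^{k-1}y^2-\frac1nm^{1+k}$ is strictly convex in $y$. As $(1+k)/n=k\le\frac12$, its Hessian determinant satisfies
\[
2k\,m^{2k-4}\big((1-k)y^2-km^2\big)\ge0\quad\mbox{for}\ y\ge m .
\]
This proves the claim.

Let $z=(T,S)\in\inte\cC$. Fix $T_*\in\cC_0$ positive definite and so small that $(T-T_*,S)\in\inte\cC\subset{\rm conv}\,\cF$. By Jensen's inequality, $T-T_*\ge\Phi(m,S)$ for some $0<m\le[S]$. After decreasing $m$ slightly,
\begin{equation}\label{p2}
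\Sigma:=T-\Phi(m,S)>0,\qquad m<[S] .
\end{equation}
These inequalities persist in a neighbourhood of $z$, with the same $m$.

{\bf Step 2.} Put $b=m^{(k-1)/2}S$. Then
\[
\kappa:=\G:\Sigma=[b]^2-m^q>0 .
\]
By \eqref{d2}, we can write $\Sigma=\frac1n\sum_ia_i\otimes a_i$ with $a_i\cdot\G a_i=\kappa$. The line $b+ra_i$ meets the hyperboloid $\{V\in\cV\ |\ [V]^2=m^q\}$ at the two roots $r_i^\pm$ of
\[
\kappa r^2+2r\,b\cdot\G a_i-\kappa=0 .
\]
Since $r_i^+r_i^-=-1$, there is a probability measure on $\{r_i^-,r_i^+\}$ with mean $0$ and variance $1$.

Averaging over $i$, we obtain a probability measure on at most $2n$ points $V$ of the hyperboloid, with mean $b$ and second moment $b\otimes b+\Sigma$. The corresponding states \eqref{d1} have barycentre $(T,S)$. All quantities are locally bounded as $z$ varies. A finite covering of $\cW$ completes the proof.
\end{proof}

The passage from Lemma \ref{L7} to oscillating fields is a standard step of convex integration, cf. \cite{DS1,DS2}.

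\begin{Lemma}\label{L8}
Let $\cW$ be as above, let $Q\subset R^n$ be bounded and open, and let $Z:Q\to\cW$ be continuous. There is a bounded sequence of divergence free fields $\tilde z_j\in C_c^\infty(Q;\cZ)$, converging weakly to $0$, such that
\[
Z+\tilde z_j\in\cC,\qquad\int_Q\dist(Z+\tilde z_j,\cF_\cW)\D X\to0 .
\]
\end{Lemma}

\begin{proof}
Let $A(\xi)(T,S)=(T\xi,S\cdot\xi)$ be the symbol of $\Div$ on $\cZ$. For $\xi\ne0$ it is onto, because the null vectors $\ell$ with $\ell\cdot\xi\ne0$ span $R^n$. As in \cite{R}, the homogeneous polynomial
\[
P=\det(AA^*)\,{\rm Id}-A^*\,{\rm adj}(AA^*)\,A
\]
satisfies $AP=0$, and $P(\xi)$ is a positive multiple of the identity on $\ker A(\xi)$.

Let $\hat z\in\ker A(\xi)$, let $F$ be a smooth periodic function with zero mean, and let $\phi$ be a cut--off function. Applying $P(\partial)$ to a cut--off plane wave gives a compactly supported, divergence free field with zero mean of the form
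\begin{equation}\label{p3}
\phi(X)\,F(N\xi\cdot X)\,\hat z+O(1/N).
\end{equation}
For two states \eqref{d1} with the same $m$, the difference lies in $\ker A(\xi)$ whenever $\xi\cdot V_1=\xi\cdot V_2=0$. Such a $\xi\ne0$ exists because $n\ge3$.

Let $z\in\cW$ and $\ep>0$. Write $z=\sum\lambda_iz_i$ as in Lemma \ref{L7}, and put $z_i'=z+(1-\ep)(z_i-z)$. The polytope spanned by the $z_i'$ has distance at least $\ep\dist(\cW,\partial\cC)$ from $\partial\cC$. The point $z$ lies on a segment parallel to $z_1'-z_2'$ whose end points are convex combinations of fewer vertices.

On a given cube, we add to $z$ a wave \eqref{p3} that stays close to this segment and is close to its end points on most of the cube. We then repeat the step on smaller cubes, with the end points in place of $z$. After finitely many steps, the field is uniformly as close to the polytope as we wish. It is also close to the vertices on an arbitrarily large fraction of the cube.

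Finally, cover most of $Q$ by small disjoint cubes on which $Z$ is nearly constant, and apply this construction on each of them. Let $\ep$, the size of the cubes and the uncovered volume tend to zero. The perturbations are bounded and have zero mean on each cube, so they converge weakly to $0$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

The closure $\overline\cU$ is a compact metrizable set of dissipative solutions. For $\psi\in C_c(\cO;[0,1])$, define
\[
H_\psi(J)=\inf_{\vv,\vt}\int\frac{\psi}{1-|\vv|}\D L_{\vv,\vt}(J),
\]
where the infimum is taken over continuous fields with $|\vv(X)|<1$ and $\vt(X)\ge0$. By approximation, we may also use Borel fields whose range is compact in $\{|\vv|<1,\ \vt\ge0\}$. As an infimum of continuous functionals, $H_\psi$ is upper semicontinuous.

The measure $L_{\vv,\vt}(J)/(1-|\vv|)$ dominates $\cD[J]$. It also dominates the singular part of $E$, and the restriction of $E^a$ to $\{S=0\}$. So if $H_\psi(J)=0$, then $J$ has neither defect nor dust in $\{\psi>0\}$.

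\medskip\noindent{\bf Step 1.} \emph{For every $\ep>0$, the open set $\{H_\psi<4\ep\}$ is dense in $\overline\cU$.}

Let $J\in\cU$, and let $\mathcal N$ be an open neighbourhood of $J$. Put $K=\supp\psi$. Replacing $J$ by a solution from Lemma \ref{L6}, we may assume that
\[
\int\psi\D E^s<\ep,\qquad J^a\in\inte\cC\ \mbox{a.e. on}\ K .
\]
Choose a compact set $\cW\subset\inte\cC$ such that
\[
\int_{\{J^a\in\inte\cW\}}\psi E^a\D X>\int\psi\D E-2\ep .
\]
Let $Z_h$ be the regularization of this new $J$, and let $Q_h=\{\psi>0,\ Z_h\in\inte\cW\}$. As $h\to0$, we have $Z_h\to J^a$ a.e. and $Z_h\to J$ weakly. By Fatou's lemma,
\begin{equation}\label{p4}
\int_{K\setminus Q_h}\psi\,T_h^{00}\D X<3\ep\quad\mbox{for all small}\ h .
\end{equation}

Apply Lemma \ref{L6} once more, and then Lemma \ref{L8} to $Z_h$ on $Q_h$. For large $j$,
\[
\tilde J=J^{\theta,h}+(1-\theta)\tilde z_j\in\cU\cap\mathcal N,\qquad\tilde J=(1-\theta)(Z_h+\tilde z_j)+\theta R\ \mbox{on}\ K .
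\]
On $Q_h$, let $(\vv,\vt)$ be the parameters of a point of $\cF_\cW$ nearest to $Z_h+\tilde z_j$, chosen measurably. Note that $L_{\vv,\vt}$ vanishes at that point. Elsewhere put $(\vv,\vt)=0$, so that $L_{\vv,\vt}=E$ there. Since $L_{\vv,\vt}$ is affine, \eqref{p4} gives
\[
H_\psi(\tilde J)\le3\ep+c\,\theta+c\int_{Q_h}\dist(Z_h+\tilde z_j,\cF_\cW)\D X .
\]
The constant $c$ depends on $\cW$, but not on $\theta$, $h$ or $j$. We choose first $\theta$, then $h$, and then $j$, and obtain $H_\psi(\tilde J)<4\ep$.

\medskip\noindent{\bf Step 2.} \emph{The set $\cU$ is residual in $\overline\cU$.}

Every $J\in\overline\cU$ equals $\bar J$ outside $\overline\cO$. Moreover, $T-1_{\partial\cO}\bar T$ is $\cC_0$--valued, because this property is weakly closed. The set $\partial\cO$ is Lebesgue null, so $J\in\cU$ as soon as $E=\bar E$ on $\partial\cO$.

Let $\Gamma_j=\partial\cO\cap\{|X|\le j\}$. The mass of a compact set is upper semicontinuous. Hence the sets $\{E(\Gamma_j)<\bar E(\Gamma_j)+1/j\}$ are open in $\overline\cU$. They contain $\cU$, and their intersection is $\cU$.

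\medskip\noindent{\bf Step 3.} Take functions $\psi_i$ with $\bigcup_i\{\psi_i>0\}=\cO$. By Baire's theorem, the solutions $J\in\cU$ with $H_{\psi_i}(J)=0$ for all $i$ are dense in $\overline\cU$. They have neither defect nor dust in $\cO$. Outside $\cO$ they coincide with $\bar J$, whose defect vanishes there by Lemma \ref{L3}. Thus they are entropy solutions, and $\bar J$ lies in their closure.

Since dissipative solutions exist for all data, the theorem is proved. \qed

\subsection{Proof of Corollary \ref{C1}}

The first item follows directly from Theorem \ref{T1}. For the other two, let $(T,S)$ be a dissipative solution and let $0\le\lambda\le1$ be a measurable function. Then
\[
(T,\lambda S)=\lambda(T,S)+(1-\lambda)(T,0)
\]
takes values in $1_{t>0}\,\cC$. By Lemma \ref{L2}, its defect is positive where $\lambda S\ne S$.

For the second item, take $\lambda$ constant. Then $(T,\lambda S)$ is a dissipative solution with the data $(U_0,\lambda s_0)$. Since $s_0>0$ a.e., the current $S$ cannot vanish near any point of $\{t=0\}$. So the turbulent region is $\{t>0\}$. The hyperplane $\{t=0\}$ carries no mass by (E3), and Theorem \ref{T1} applies.

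For the third item, suppose first that the defect is non--zero. Then the dissipative solution is a limit of entropy solutions without being one, so there are infinitely many of these.

Suppose now that $\Div S\ne s_0\delta_{t=0}$. The smooth field $S^h=S*\omega_h+he_0$ is timelike, and $\Div S^h\ge f_h:=(s_0\delta_{t=0})*\omega_h\ge0$. Solve
\[
\Div(\lambda_hS^h)=f_h,\qquad\lambda_h=0\ \mbox{for}\ t\le0,
\]
by the method of characteristics. Since $\Div((1-\lambda_h)S^h)\ge0$, we have $0\le\lambda_h\le1$. As $S^h\to S$ in $L^1_{\rm loc}$, a weak-$*$ limit $\lambda$ of $\lambda_h$ satisfies $\Div(\lambda S)=s_0\delta_{t=0}$. Hence $(T,\lambda S)$ is a dissipative solution with $\lambda S\ne S$. Its defect is non--zero, and we are back in the previous case. \qed

\section{Conclusion}\label{c}

For the ultra--relativistic Euler system in two or more space dimensions, the energy defect of a dissipative solution supplies everything that is needed to remove it. The entropy solutions are therefore dense in the dissipative solutions with the same data. This complements the approximation theorem of Sz\'ekelyhidi and Wiedemann \cite{SW} for incompressible fluids, in which the data are perturbed. It also shows that the local entropy inequality is far from being a selection criterion.

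Two questions remain open. The first is whether integrable data always admit an integrable entropy solution. Our construction creates no dust, but it inherits whatever dust $\bar J$ has outside its turbulent region. We do not know whether such dust can be forced to form from integrable data.

The second concerns other equations of state. We used that $T$ is trace free. Because of this, the mean value of $T$ does not determine the mean pressure, and the pressure can be lowered in \eqref{p2}. For $p=\kappa\varrho$ with $\kappa\ne1/d$, this freedom is lost, and the analogue of Lemma \ref{L7} would require a different argument.

\end{document}
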